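\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ret}[1]{\overset{#1}{\hookrightarrow}}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title[Spaces of uniformly convergent Fourier series]{Universality of the spaces of uniformly convergent Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Uniformly convergent Fourier series, Vilenkin systems, Grothendieck's theorem, cotype, approximation property}

\begin{abstract}
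By a theorem of Bourgain, the dual of the disc algebra has cotype $2$ and satisfies Grothendieck's theorem. We show that both statements fail for the space of uniformly convergent Fourier series: it contains all finite-dimensional normed spaces as uniformly complemented subspaces. This holds on every infinite compact metrizable abelian group and for every enumeration of its characters. For the trigonometric system, for power series and for all Vilenkin systems, the space of functions with uniformly bounded partial sums is isomorphic to Johnson's space $C_\infty$. In particular, it fails the approximation property.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded function $f$ on the circle $\T=\R/\Z$, let $\|f\|_U$ be the supremum of the uniform norms of the partial sums of its Fourier series. The functions with $\|f\|_U<\infty$ form a Banach space $U_\infty$, and those whose Fourier series converge uniformly form its closed subspace $U$. If only nonnegative frequencies are allowed, we obtain the spaces of power series $U^+_\infty$ and $U^+$. All spaces in this paper are complex.

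The space $U^+$ shares many deep properties with the disc algebra $A(\mathbb D)$. Vinogradov \cite{Vin} and Kislyakov \cite{Kis} proved for it the theorems on interpolation and majorization of square summable sequences by Taylor coefficients, and Oberlin \cite{Ob} proved the Rudin--Carleson theorem. The Banach space structure was studied by Bourgain \cite{BU} and Saccone \cite{Sac}. It is shown in \cite{Sac} that spaces of uniformly convergent Fourier series, like $A(\mathbb D)$, have the Dunford--Pettis and Pe\l czy\'nski properties and weakly sequentially complete duals. The same paper extends theorems of Mooney and Sarason from $H^\infty$ to $U_\infty^+$. For expansions in orthogonal polynomials, see \cite{Obe}.

In \cite{BA} Bourgain established stronger properties of the disc algebra. The duals of $A(\mathbb D)$ and $H^\infty$ have cotype $2$. Grothendieck's theorem holds: all operators $A(\mathbb D)\to\ell^1$ are $2$-summing, and all operators $A(\mathbb D)^*\to\ell^2$ are absolutely summing. Finally, $H^\infty$ has the Dunford--Pettis property. As far as we know, it has remained open whether any of these results holds for $U$ and $U_\infty$, and whether $U_\infty$ has the approximation property.

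We answer all these questions in the negative, and we determine $U_\infty$ up to isomorphism. The first result does not depend on the group or on the order of summation, so we describe the general setting.

Let $\Gamma$ be a countably infinite abelian group. Each $\gamma\in\Gamma$ defines a character $e_\gamma$ of the compact dual group $\widehat\Gamma$. Given an enumeration $\gamma_0,\gamma_1,\ldots$ of $\Gamma$, put
$$
S_nf=\sum_{k<n}\widehat f(\gamma_k)e_{\gamma_k},\qquad \|f\|_U=\sup_n\|S_nf\|_\infty.
$$
Let $U_\infty(\Gamma)$ be the space of all series with $\|f\|_U<\infty$. Every such series is the Fourier series of a bounded function. The uniformly convergent series form the closure $U(\Gamma)$ of the polynomials in this space.

The enumeration $0,1,-1,2,-2,\ldots$ of $\Z$ gives $U$ and $U_\infty$; using only symmetric sums leads to an equivalent norm. A \emph{Vilenkin system} corresponds to $\Gamma=\bigoplus_{j\ge0}\Z_{p_j}$, where the integers $p_j\ge2$ are arbitrary and the element $(n_0,n_1,\ldots)$, $0\le n_j<p_j$, has the number $\sum_jn_jp_0\cdots p_{j-1}$. The Walsh system is the case $p_j\equiv2$.

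For normed spaces $E$ and $X$ we write $E\ret{C}X$ if there are linear operators $J\colon E\to X$ and $\Pi\colon X\to E$ such that
$$
\Pi J=\id_E,\qquad \|J\|\,\|\Pi\|\le C.
$$
In this case $E$ is $C$-isomorphic to a $C$-complemented subspace of $X$. Such relations can be composed, and the constants multiply.

\begin{theorem}\label{local}
For every countably infinite abelian group $\Gamma$, every enumeration of $\Gamma$ and every finite-dimensional normed space $E$ we have
$$
E\ret{300}U(\Gamma).
$$
\end{theorem}

For the classical systems we can say more. Fix a sequence $(E_s)$ of finite-dimensional spaces which is dense for the Banach--Mazur distance in each dimension and in which every term occurs infinitely often. Johnson's spaces (see \cite{Joh}) are
$$
C_0=\Big(\bigoplus_sE_s\Big)_{c_0},\qquad C_\infty=\Big(\bigoplus_sE_s\Big)_{\ell^\infty}.
$$

\begin{theorem}\label{global}
Let $(X,X_\infty)$ be $(U,U_\infty)$, or $(U^+,U_\infty^+)$, or the pair $(U(\Gamma),U_\infty(\Gamma))$ for any Vilenkin system. Then $C_0$ is isomorphic to a complemented subspace of $X$, and $X_\infty$ is isomorphic to $C_\infty$.
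\end{theorem}

In particular, the spaces of trigonometric series, power series and Walsh series with uniformly bounded partial sums are isomorphic to each other.

\begin{corollary}
\emph{(a)} Let $X$ be $U^+$ or any of the spaces $U(\Gamma)$. Then $X^*$ has no finite cotype. Some operator $X\to\ell^1$ does not factor through a Hilbert space, and some operator $X^*\to\ell^2$ is not absolutely summing. The space $X$ is not isomorphic to a quotient of $A(\mathbb D)$ or $H^\infty$.

\emph{(b)} For the pairs in Theorem~\ref{global}, both $X_\infty$ and $X^{**}$ contain a complemented copy of the dual of every separable Banach space. They have neither the approximation property nor the Dunford--Pettis property.
\end{corollary}

The first space without the approximation property was constructed by Enflo \cite{Enf}, and the best known natural example is $B(\ell^2)$, due to Szankowski \cite{Sza}. Part (b) gives an example among the classical spaces of functions of one variable. The space $X$ itself has a basis.

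The main step of the proof concerns functions on a finite abelian group with the norm $\max(\|a\|_\infty,\delta^{-1}\|\widehat a\|_\infty)$. Using Gauss sums, we show that these spaces already contain all finite-dimensional spaces as well complemented subspaces. We then reproduce this norm by means of partial sums. Szemer\'edi's theorem is used to handle arbitrary enumerations, and it is not needed for ordinary trigonometric series. We do not know whether Theorem~\ref{global} holds for every enumeration.

\section{Preliminaries}

\subsection{Ordered groups and partial sums}

By an \emph{ordered group} we mean a countable abelian group $\Gamma$ with a linear order. No compatibility of the order with addition is assumed. An \emph{initial segment} is a set which contains, together with each of its elements, all smaller ones. Let $\Pol(\Gamma)$ be the space of finite linear combinations of the characters $e_\gamma$, with the norm
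$$
\|f\|_U=\sup_I\|S_If\|_\infty,\qquad S_If=\sum_{\gamma\in I}\widehat f(\gamma)e_\gamma,
$$
where $I$ runs over all initial segments. We have
$$
\|\widehat f\|_\infty\le\|f\|_\infty\le\|f\|_U\le\|\widehat f\|_1.
$$
Norms of functions and the pairing $\langle f,g\rangle=\int f\bar g$ refer to the Haar probability measure, and norms of Fourier coefficients refer to the counting measure. For an enumerated group, $\Pol(\Gamma)$ is dense in $U(\Gamma)$. Thus Theorem~\ref{local} follows if we prove that
\begin{equation}\label{goal}
E\ret{300}\Pol(\Gamma)
\end{equation}
for every infinite ordered group $\Gamma$ and every finite-dimensional $E$.

Products of ordered sets are always ordered lexicographically: two points are compared by the \emph{last} coordinate in which they differ. The next lemma rests on splitting an initial segment according to the digits of its endpoint, a standard device for Vilenkin systems; see \cite{You} and \cite[Section 2.2]{Tse}.

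\begin{lemma}\label{product}
Let $u,\psi\in\Pol(\Gamma_1)$, $v\in\Pol(\Gamma_2)$ and $F=\sum_{b\in\Gamma_2}F_b\otimes e_b\in\Pol(\Gamma_1\times\Gamma_2)$. Put $C_\psi F(y)=\int F(x,y)\overline{\psi(x)}\,dx$. Then
\begin{gather}
\|u\otimes v\|_U\le\|u\|_\infty\|v\|_U+\|u\|_U\|\widehat v\|_\infty;\label{tensor}\\
\|F_b\|_U\le2\|F\|_U;\label{fibre}\\
\|C_\psi F\|_U\le\|\psi\|_1\|F\|_U.\label{contract}
\end{gather}
\end{lemma}

\begin{proof}
An initial segment $I$ of the product has the form $(\Gamma_1\times I_2)\cup(I_1\times\{b\})$, where $I_1$ and $I_2$ are initial segments, $b\notin I_2$, and the second set may be absent. Hence
$$
S_I(u\otimes v)=u\otimes S_{I_2}v+\widehat v(b)\,S_{I_1}u\otimes e_b,
$$
which gives \eqref{tensor}. The function $S_{I_1}F_b\otimes e_b$ is a difference of two partial sums of $F$, which gives \eqref{fibre}. Finally, $S_{I_2}C_\psi F=C_\psi S_{\Gamma_1\times I_2}F$.
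\end{proof}

A map between groups is \emph{affine} if it is a homomorphism followed by a translation.

\begin{lemma}\label{transfer}
Let $\Gamma'$ and $\Gamma$ be ordered groups. Suppose that for every finite subset of $\Gamma'$ there is an affine map $\tau\colon\Gamma'\to\Gamma$ which is strictly increasing on this subset. If $\dim E<\infty$ and $E\ret{C}\Pol(\Gamma')$, then $E\ret{C+\eps}\Pol(\Gamma)$ for every $\eps>0$. The new embedding is obtained from the old one by replacing each character $e_c$ with $e_{\tau(c)}$, for one of the given maps $\tau$.
\end{lemma}

\begin{proof}
Let $J$ and $\Pi$ be the given operators. The spectra of all functions in $JE$ lie in one finite set $\Sigma$. For a finite nonempty set $A\subset\Gamma'$, consider the kernel
$$
\kappa=|A|^{-1}\Big|\sum_{a\in A}e_a\Big|^2\ge0,\qquad \widehat\kappa(c)=\frac{|A\cap(A+c)|}{|A|}.
$$
Taking a large box in the subgroup generated by $\Sigma$, we make $\widehat\kappa$ as close to $1$ on $\Sigma$ as we wish. In particular, $\Sigma\subset A-A$. Let $\tau=\gamma+h$ be strictly increasing on $A-A$, where $h$ is a homomorphism, and let $h^*$ be the dual homomorphism. For $f$ with spectrum in $A-A$ and for $F\in\Pol(\Gamma)$, define
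\begin{align*}
\iota f(t)&=\sum_c\widehat f(c)e_{\tau(c)}(t)=e_\gamma(t)f(h^*t),\\
\pi F(x)&=\sum_c\widehat\kappa(c)\widehat F(\tau(c))e_c(x)=\int F(t)\overline{e_\gamma(t)}\,\kappa(x-h^*t)\,dt.
\end{align*}
Since $h(c)\ne0$ for nonzero $c\in A-A$, we have $\int\kappa(x-h^*t)\,dt=1$. So both operators are contractions for the uniform norm.

As $\tau$ preserves the order on $A-A$, each partial sum of $\iota f$ is the image under $\iota$ of a partial sum of $f$. Likewise, each partial sum of $\pi F$ is the image under $\pi$ of a partial sum of $F$. Thus both operators are contractions for $\|\cdot\|_U$.

Finally, $\pi\iota f=\kappa*f$, so the operator $\Theta=\Pi\pi\iota J$ is arbitrarily close to $\id_E$. The operators $\iota J$ and $\Theta^{-1}\Pi\pi$ have the required properties.
\end{proof}

We shall use the Fej\'er and de la Vall\'ee Poussin kernels on $\T$:
$$
\K_N=\sum_{|k|<N}\Big(1-\frac{|k|}N\Big)e_k,\qquad \V_N=2\K_{2N}-\K_N.
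$$
Here $\|\V_N\|_1\le3$ and $0\le\widehat\V_N\le1$. Moreover, $\widehat\V_N=1$ on $[-N,N]$ and $\widehat\V_N=0$ outside $[-2N,2N]$.

\subsection{Lexicographic configurations and outline of the proof}

A \emph{model group} $D$ is either $\Z$ or the vector space $\F_p^{(\infty)}$ of countably infinite dimension over the field with $p$ elements, $p$ prime. It is the union of the increasing finite sets $B_n$, where $B_n=\{-2^n,\ldots,2^n\}$ in the first case and $B_n=\F_p^n$ in the second.

For every infinite abelian group $\Gamma$ there is a model group $D$ such that each finite subset of $D$ is mapped injectively by some homomorphism $D\to\Gamma$. Indeed, $D=\Z$ works unless $\Gamma$ has finite exponent. In the latter case the subgroup $\{\gamma:p\gamma=0\}$ is infinite for some prime $p$.

We need the following density theorem.

\smallskip
\noindent\emph{For every finite $A\subset D$ and every $\eta>0$ there is a finite nonempty set $T=T(A,\eta)\subset D$ such that each subset of $T$ with at least $\eta|T|$ elements contains $\alpha(A)$ for some affine map $\alpha\colon D\to D$ which is injective on $A$.}
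\smallskip

For $\Z$ this is Szemer\'edi's theorem on arithmetic progressions \cite{Sze}. For $\F_p^{(\infty)}$ it is the theorem of Furstenberg and Katznelson \cite{FK1,FK2} that, for large $n$, every subset of $\F_p^n$ of density at least $\eta$ contains an affine subspace of a prescribed dimension.

The next lemma is in the spirit of the canonical ordering theorems of Ramsey theory; compare \cite{NPRV}.

\begin{lemma}\label{ramsey}
Let $D$ be a model group, let $A\subset D$ be finite and nonempty, and let $d\ge1$. There is a finite set $B\subset D$ with the following property. For every linear order on $B$ there are linear orders $<_1,\ldots,<_d$ on $A$ and an affine map $\tau\colon D^d\to D$ which restricts to a strictly increasing map $(A,<_1)\times\cdots\times(A,<_d)\to B$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix finite nonempty sets $A_1,A_2\subset D$. We find $B$ such that, for every order on $B$, some affine map sends $A_1\times A_2$ injectively into $B$ and sends the fibres $A_1\times\{a\}$ into pairwise disjoint order intervals.

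There is an integer $M$, depending only on $A_2$, with the following property. For every finite $T\subset D$ there are an arbitrarily large finite set $B$ and a random affine map $\beta\colon D\to D$ such that always $\beta(A_2)+T\subset B$, and
\begin{equation}\label{pairs}
\mathbb P\{\beta(a)=v,\ \beta(a')=v'\}\le M|B|^{-2}
\end{equation}
for all distinct $a,a'\in A_2$ and all $v,v'\in D$.

For $D=\F_p^{(\infty)}$, let $B$ be a finite subspace containing $T$. Choose $\beta$ uniformly among the affine maps from the span of $A_2$ into $B$, and extend it to $D$. Then $M=1$. For $D=\Z$, suppose that $A_2\subset[-m,m]$ and $T\subset[-n,n]$. Take $\beta(a)=u+ax$ with $u,x$ independent and uniform in $\{1,\ldots,n\}$, and take $B=\{k:|k|\le(m+2)n\}$. Then $M=(2m+5)^2$ works.

Put $r=2M|A_2|^2$ and $T=T(A_1,\frac12r^{-|A_2|})$, and choose $B$ as above with $|B|\ge r$. Given an order on $B$, cut $B$ into $r$ order intervals of size at most $2|B|/r$, and regard them as colours. Call $t\in T$ \emph{good} if the points $t+\beta(a)$, $a\in A_2$, have pairwise distinct colours. By \eqref{pairs}, a fixed $t$ fails to be good with probability at most
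$$
\frac{|A_2|^2}2\cdot\frac{2M}r=\frac12.
$$
Fix $\beta$ for which at least half of the points of $T$ are good. At least $\frac12r^{-|A_2|}|T|$ good points produce the same list of colours. The set of these points contains $\alpha(A_1)$, where $\alpha$ is affine and injective on $A_1$. The map $(a_1,a_2)\mapsto\alpha(a_1)+\beta(a_2)$ is as required.

\emph{Step 2.} Apply Step 1 to $A_1$ and $A_2'=T(A_2,1/|A_1|!)$, and call the resulting map $\tau$. Each fibre induces an order on $A_1$. The set of points of $A_2'$ which induce the most frequent order contains $\alpha'(A_2)$, where $\alpha'$ is affine and injective on $A_2$. Hence $(a_1,a_2)\mapsto\tau(a_1,\alpha'(a_2))$ is strictly increasing on the product of $A_1$ and $A_2$, for suitable orders on these sets.

\emph{Step 3.} The lemma is trivial for $d=1$. If $B'$ works for $d$, apply Step 2 to $A_1=A$ and $A_2=B'$, and then apply the induction hypothesis to the order obtained on $B'$. Composing the affine maps gives the case $d+1$.
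\end{proof}

Now let $\Gamma$ be an infinite ordered group, and let $D$ be a model group for it. Apply the lemma with $d=3$ and $A=B_n$, ordering $B$ by means of a homomorphism $D\to\Gamma$ which is injective on $B$. For each $n$ we get three orders on $B_n$. Along a subsequence, their restrictions to every finite set stabilize. This gives three ordered copies $D_1,D_2,D_3$ of $D$ such that $\Gamma'=D_1\times D_2\times D_3$ satisfies the hypothesis of Lemma~\ref{transfer}.

For $\delta>0$, let $W(D,\delta)$ be the space of polynomials on $\widehat D$ with the norm
$$
\|g\|_{(\delta)}=\max\big(\|g\|_\infty,\ \delta^{-1}\|\widehat g\|_\infty\big).
$$
We shall prove two statements for every finite-dimensional $E$ and every $\eps>0$:
\begin{gather}
E\ret{5+\eps}W(D,\delta)\quad\text{for some }\delta>0;\label{first}\\
E\ret{C}W(D,\delta)\quad\Longrightarrow\quad E\ret{54C}\Pol(D_1\times D_2\times D_3).\label{second}
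\end{gather}
Since $5\cdot54<300$, these statements and Lemma~\ref{transfer} imply \eqref{goal}. They are proved in Sections 3 and 4. Theorem~\ref{global} and the corollary are derived in Section 5.

\section{The proof of \eqref{first}}

\subsection{Reduction to vanishing conditions on a finite group}

Let $\G$ be the class of nontrivial finite cyclic groups if $D=\Z$, and the class of groups $\F_p^n$, $n\ge1$, if $D=\F_p^{(\infty)}$. This class is closed under duality. For $G\in\G$, $Y\subset G$ and $\Lambda\subset\widehat G$, put
$$
X(G,\delta;Y,\Lambda)=\{a\colon G\to\mathbb C:\ a=0\text{ on }Y,\ \widehat a=0\text{ on }\Lambda\},
$$
with the norm $\|\cdot\|_{(\delta)}$. Here $\widehat a(\chi)=|G|^{-1}\sum_ya(y)\overline{\chi(y)}$, and the characters of $G$ are written multiplicatively. For $\delta=1$ the norm is just $\|a\|_\infty$.

\begin{lemma}\label{encode}
There are $G\in\G$, $Y$ and $\Lambda$ such that $E\ret{1+\eps}X(G,1;Y,\Lambda)$.
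\end{lemma}

\begin{proof}
Choose a real-linear map $u\colon E\to\R^m$ with $\|x\|\le\|ux\|_\infty\le(1+\eps)\|x\|$. By starting with strict inequalities on the unit sphere and perturbing $u$, we may assume that $uE$ has a basis of rational vectors. Then $uE$ is the real kernel of an integer matrix $(c_{kj})$. Let $Z=uE+i\,uE$ be the complex kernel, with the uniform norm. The maps
$$
x\mapsto ux-i\,u(ix),\qquad ux+i\,ux'\mapsto\tfrac12(x+ix')
$$
are complex-linear, and their composition is $\id_E$. The second has norm at most $1$. The first has norm at most $1+\eps$, because a complex functional and its real part have equal norms. So $E\ret{1+\eps}Z$.

Next we describe $Z$ by equations with coefficients $0$ and $1$. Fix an integer $M>\max|c_{kj}|$. Introduce variables $z^+_{j,s}$ and $z^-_{j,s}$ for $j\le m$, $s\le M$, and impose the equations
$$
z^+_{j,s}+z^-_{j,t}=0\quad(\text{all }j,s,t),\qquad
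\sum_j\sum_{s=1}^{|c_{kj}|}z_{j,s}^{\operatorname{sign}c_{kj}}=0\quad(\text{all }k).
$$
The solutions are exactly the vectors $z^\pm_{j,s}=\pm a_j$ with $a\in Z$. Thus, for a finite set $\Omega$ and some subsets $\Omega_1,\ldots,\Omega_r$, the space $Z$ is isometric to
$$
\Big\{z\in\ell^\infty(\Omega):\ \sum_{\omega\in\Omega_k}z_\omega=0,\ 1\le k\le r\Big\}.
$$
Every vector of this space also satisfies $\sum_{\omega\in\Omega}z_\omega=0$.

Take $G=\prod_{k=1}^{r+|\Omega|}\Z_{q_k}$, where the $q_k$ are distinct primes if $D=\Z$ and are all equal to $p$ otherwise. Then $G\in\G$. For $\omega\in\Omega$, let $y_\omega\in G$ have the coordinates $\mathbf 1_{\Omega_1}(\omega),\ldots,\mathbf 1_{\Omega_r}(\omega)$, followed by the indicator vector of $\omega$. These points are distinct. Let $Y$ be the set of all other points of $G$, and let $\Lambda=\{1,\chi_1,\ldots,\chi_r\}$, where $\chi_k(y)=\exp(2\pi iy_k/q_k)$. If $a=0$ on $Y$, then
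$$
|G|\,\widehat a(1)=\sum_{\omega\in\Omega}a(y_\omega),\qquad
|G|\big(\widehat a(\chi_k)-\widehat a(1)\big)=(e^{-2\pi i/q_k}-1)\sum_{\omega\in\Omega_k}a(y_\omega).
$$
Hence $X(G,1;Y,\Lambda)$ is isometric to $Z$.
\end{proof}

\subsection{Removal of the spectral conditions}

We need maps whose compositions with all nontrivial characters have nearly the smallest possible Fourier coefficients.

\begin{lemma}\label{flat}
Let $G\in\G$, let $\Lambda$ be a finite index set, and let $\eta>0$. There are groups $H_\lambda$ and maps $b_\lambda\colon H_\lambda\to G$, $\lambda\in\Lambda$, such that $G\times\prod_\lambda H_\lambda\in\G$, $|H_\lambda|\ge\eta^{-2}$, and
$$
\|\widehat{\chi\circ b_\lambda}\|_\infty\le(1+\eta)|H_\lambda|^{-1/2}\qquad\text{for all }\chi\in\widehat G,\ \chi\ne1.
$$
\end{lemma}

\begin{proof}
Let $D=\Z$. Choose distinct primes $q_\lambda\ge\eta^{-2}$ congruent to $1$ modulo $|G|$, and put $H_\lambda=\Z_{q_\lambda}$. The product group is cyclic. On the nonzero residues, let $b_\lambda$ be a homomorphism of the multiplicative group onto $G$, and put $b_\lambda(0)=0$. Away from zero, $\chi\circ b_\lambda$ is a nontrivial multiplicative character. Its Gauss sums have modulus $\sqrt{q_\lambda}$ or $0$. So all Fourier coefficients of $\chi\circ b_\lambda$ have modulus at most $(\sqrt{q_\lambda}+1)/q_\lambda$.

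Let $D=\F_p^{(\infty)}$. Choose a large finite field $\F$ of characteristic $p$ and an additive surjection $\ell\colon\F\to G$. Put $H_\lambda=\F^2$ and $b_\lambda(u,v)=\ell(uv)$. The additive character $\chi\circ\ell$ is nontrivial. Summing first over $v$, we see that exactly one value of $u$ contributes to each Fourier coefficient of $\chi\circ b_\lambda$. All these coefficients therefore have modulus $|\F|^{-1}$.
\end{proof}

The following lemma is the central point of the paper.

\begin{lemma}\label{remove}
For all $G\in\G$, $\delta>0$, $Y$, $\Lambda$ and $\eps>0$ there are $G'\in\G$, $\delta'>0$ and $Y'\subset G'$ such that
$$
X(G,\delta;Y,\Lambda)\ret{1+\eps}X(G',\delta';Y',\emptyset).
$$
If $Y$ is empty, then so is $Y'$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda\neq\emptyset$. Fix a linear projection $P$ of $X(G,\delta;Y,\emptyset)$ onto $X(G,\delta;Y,\Lambda)$. The operator $\id-P$ vanishes on the kernel of the map $a\mapsto\widehat a|_\Lambda$. Hence there is a constant $M$ such that
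\begin{equation}\label{correct}
\|a-Pa\|_{(\delta)}\le M\max_{\chi\in\Lambda}|\widehat a(\chi)|,\qquad a\in X(G,\delta;Y,\emptyset).
\end{equation}

Now apply Lemma~\ref{flat} with a small $\eta$, using the characters in $\Lambda$ as indices. Put $H=\prod_\lambda H_\lambda$ and $h=|H|^{1/2}$. For $w\in H$ and $\chi\in\widehat G$, define
\begin{gather*}
b(w)=\sum_{\lambda\in\Lambda}b_\lambda(w_\lambda),\qquad c(w)=\prod_{\lambda\in\Lambda}\lambda(b_\lambda(w_\lambda)),\\
\theta_\chi(w)=\chi(b(w))\overline{c(w)}=\prod_{\lambda\in\Lambda}(\chi\bar\lambda)(b_\lambda(w_\lambda)).
\end{gather*}
If $\chi\notin\Lambda$, all the characters $\chi\bar\lambda$ are nontrivial. Therefore
\begin{equation}\label{theta1}
\|\widehat{\theta_\chi}\|_\infty\le(1+\eta)^{|\Lambda|}h^{-1},\qquad\chi\notin\Lambda.
\end{equation}
Each $\theta_\chi$ is unimodular, and for $\chi\in\Lambda$ it does not depend on the coordinate $w_\chi$. By Parseval's identity and the Cauchy--Schwarz inequality,
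\begin{equation}\label{theta2}
\|\widehat{\theta_\chi}\|_1\le h\quad\text{for all }\chi,\qquad
\|\widehat{\theta_\chi}\|_1\le h|H_\chi|^{-1/2}\le\eta h\quad\text{for }\chi\in\Lambda.
\end{equation}

Set $G'=G\times H$, $\delta'=\delta/h$ and $Y'=\{(y,w):y+b(w)\in Y\}$. Consider the operators
$$
Ja(y,w)=a(y+b(w))\overline{c(w)},\qquad
QF(y)=\frac1{|H|}\sum_{w\in H}F(y-b(w),w)\,c(w).
$$
Both are contractions for the uniform norm, and $QJ=\id$. If $a=0$ on $Y$, then $Ja=0$ on $Y'$. If $F=0$ on $Y'$, then $QF=0$ on $Y$. A change of the variable $y$ gives
$$
\widehat{Ja}(\chi,\xi)=\widehat a(\chi)\widehat{\theta_\chi}(\xi),\qquad
\widehat{QF}(\chi)=\sum_{\xi\in\widehat H}\widehat F(\chi,\xi)\overline{\widehat{\theta_\chi}(\xi)}.
$$
If $\widehat a=0$ on $\Lambda$, the first formula and \eqref{theta1} show that
$$
\|Ja\|_{(\delta')}\le(1+\eta)^{|\Lambda|}\|a\|_{(\delta)}.
$$
The second formula and \eqref{theta2} show that
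$$
\|QF\|_{(\delta)}\le\|F\|_{(\delta')},\qquad
\max_{\chi\in\Lambda}|\widehat{QF}(\chi)|\le\eta\delta\|F\|_{(\delta')}.
$$
By \eqref{correct}, the operator $\Pi=PQ$ from $X(G',\delta';Y',\emptyset)$ to $X(G,\delta;Y,\Lambda)$ has norm at most $1+M\eta\delta$, and $\Pi J=\id$. Since $M$ does not depend on $\eta$, it remains to take $\eta$ small enough.
\end{proof}

\subsection{Duality and passage to the model group}

The Fourier transform of the function $\delta^{-1}\widehat a$ on $\widehat G$ equals $(\delta|G|)^{-1}a(-y)$. Thus $a\mapsto\delta^{-1}\widehat a$ is an isometry of $X(G,\delta;Y,\Lambda)$ onto
$$
X\big(\widehat G,(\delta|G|)^{-1};\Lambda,-Y\big).
$$
It exchanges the two kinds of vanishing conditions.

Start with the space given by Lemma~\ref{encode}. Apply Lemma~\ref{remove}, then this isometry, and then Lemma~\ref{remove} again. No vanishing conditions remain. So for every $\eps>0$ there are $G\in\G$ and $\delta>0$ such that
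$$
E\ret{1+\eps}X(G,\delta;\emptyset,\emptyset).
$$
To finish the proof of \eqref{first}, we check that $X(G,\delta;\emptyset,\emptyset)\ret{5}W(D,\delta)$.

If $D=\F_p^{(\infty)}$ and $G=\F_p^n$, functions on $G$ are the polynomials with spectrum in $B_n$. The orthogonal projection onto them is an average over a subgroup of $\widehat D$, so it is a contraction of $W(D,\delta)$.

If $D=\Z$ and $G=\Z_N$, put
$$
Ja(x)=\frac1N\sum_{y=0}^{N-1}a(y)\V_N(x-y/N),\qquad \Pi g(y)=(\K_N*g)(y/N).
$$
The averages over $y$ of $\K_N(x-y/N)$ and $\K_{2N}(x-y/N)$ are $1$ and $1+\cos2\pi Nx$. Hence $\|Ja\|_\infty\le5\|a\|_\infty$. Also $\|\Pi g\|_\infty\le\|g\|_\infty$. On the Fourier side,
$$
\widehat{Ja}(k)=\widehat\V_N(k)\,\widehat a(k\bmod N),\qquad
\widehat{\Pi g}(k)=\sum_{l\equiv k\ (\mathrm{mod}\ N)}\widehat\K_N(l)\widehat g(l).
$$
The weights $\widehat\K_N(l)$ in the last sum are nonnegative and add up to $1$, and $\widehat\V_N=1$ on their support. Therefore $\|J\|\le5$, $\|\Pi\|\le1$ and $\Pi J=\id$.

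\section{The proof of \eqref{second}}

\subsection{Polynomials with spectrum in a cube}

In the first two subsections $D$ is a model group with an arbitrary linear order. Apply Lemma~\ref{ramsey} to a two-point set. For every $d$ we obtain $\gamma,\xi_1,\ldots,\xi_d\in D$ such that the points
\begin{equation}\label{cube}
\gamma+c_1\xi_1+\cdots+c_d\xi_d,\qquad c\in\{0,1\}^d,
\end{equation}
are distinct and are ordered lexicographically, with some order of the two digits in each position. Replacing $(\gamma,\xi_s)$ by $(\gamma+\xi_s,-\xi_s)$ exchanges the digits in position $s$. So the order of the digits in each position can be prescribed.

We first use the Rudin--Shapiro construction \cite{Rud}.

\begin{lemma}\label{RS}
For every $d\ge1$ there is $R\in\Pol(D)$ with $\|R\|_U\le4$ which has exactly $2^d$ nonzero coefficients, each of modulus $2^{-d/2}$.
\end{lemma}

\begin{proof}
Let $0$ precede $1$ in all positions. Put $P_0=Q_0=e_\gamma$ and
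$$
P_s=P_{s-1}+e_{\xi_s}Q_{s-1},\qquad Q_s=P_{s-1}-e_{\xi_s}Q_{s-1}.
$$
Then $|P_s|^2+|Q_s|^2=2^{s+1}$. The spectrum of $P_{s-1}$ precedes that of $e_{\xi_s}Q_{s-1}$, and translation by $\xi_s$ preserves the order on the spectrum of $Q_{s-1}$. Hence the numbers $u_s=\max(\|P_s\|_U,\|Q_s\|_U)$ satisfy $u_0=1$ and $u_s\le2^{s/2}+u_{s-1}$. So $u_d\le4\cdot2^{d/2}$, and we take $R=2^{-d/2}P_d$.
\end{proof}

Next we need the fact that partial sums are unbounded for every order. For enumerations this is a special case of Olevskii's theorem on uniformly bounded orthonormal systems \cite{Ole}. We include a direct proof; for the use of cubes in this context, see Fournier and Pigno \cite{FP}.

\begin{lemma}\label{unbounded}
The ratio $\|f\|_U/\|f\|_\infty$ is unbounded on $\Pol(D)\setminus\{0\}$.
\end{lemma}

\begin{proof}
Take an even $d$ in \eqref{cube}. Let $1$ precede $0$ in the odd positions and follow $0$ in the even ones. Put $t_s=(-1)^sd^{-1/2}$, $P_0=0$, $Q_0=e_\gamma$, and
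$$
P_s=P_{s-1}+t_se_{\xi_s}Q_{s-1},\qquad Q_s=e_{\xi_s}Q_{s-1}-t_sP_{s-1}.
$$
Then $|P_s|^2+|Q_s|^2=(1+1/d)^s$, so $\|P_d\|_\infty\le2$. At the origin of $\widehat D$ we have $P_s+iQ_s=(1-it_s)(P_{s-1}+iQ_{s-1})$, whence
$$
Q_s(0)=(1+1/d)^{\lfloor s/2\rfloor}\ge1.
$$
In the sum $P_d=\sum_st_se_{\xi_s}Q_{s-1}$, all frequencies of the $s$-th term have their last nonzero digit in position $s$. They precede $\gamma$ exactly when $s$ is odd. Thus, for $I=\{\gamma':\gamma'<\gamma\}$,
$$
|S_IP_d(0)|=d^{-1/2}\sum_{s\text{ odd}}Q_{s-1}(0)\ge\sqrt d/2.
$$
Since $d$ is arbitrarily large, the lemma follows.
\end{proof}

\subsection{A polynomial of Fej\'er type and its dual functional}

\begin{lemma}\label{fejer}
There are arbitrarily large $L$ for which one can find $\Phi,\psi\in\Pol(D)$ with
$$
\|\Phi\|_\infty\le1,\qquad\|\Phi\|_U\le L,\qquad\langle\Phi,\psi\rangle=1,\qquad\|\psi\|_1\le6,
$$
and
\begin{equation}\label{small}
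|\langle f,\psi\rangle|\le3L^{-1}\|f\|_U\qquad\text{for all }f\in\Pol(D).
\end{equation}
\end{lemma}

\begin{proof}
Let $L_n$ be the maximum of $\|f\|_U$ over the polynomials with spectrum in $B_n$ and $\|f\|_\infty\le1$. These numbers are nondecreasing and tend to infinity by Lemma~\ref{unbounded}. By the Cauchy--Schwarz inequality, $L_n\le|B_n|^{1/2}$.

If $D=\Z$, then $L_n=O(2^{n/2})$, so $L_{n+1}\le2L_n$ for infinitely many $n$. Take such an $n$ and put $V=\V_{2^n}$. If $D=\F_p^{(\infty)}$, take any $n$ and put $V=\sum_{\gamma\in B_n}e_\gamma$. Set $L=L_n$. In both cases $\widehat V=1$ on $B_n$, $\|V\|_1\le3$, and
\begin{equation}\label{doubling}
\|V*f\|_U\le2L\|V*f\|_\infty\le6L\|f\|_\infty.
\end{equation}

Choose an extremal polynomial $\Phi$ in the definition of $L_n$. After multiplying it by a unimodular constant, we have $S_I\Phi(x_0)=L$ for some initial segment $I$ and some point $x_0$. Define the polynomial $\psi$ by
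$$
\langle f,\psi\rangle=L^{-1}S_I(V*f)(x_0).
$$
Then $\langle\Phi,\psi\rangle=1$, and \eqref{doubling} gives $\|\psi\|_1\le6$. The identity $S_I(V*f)=V*S_If$ gives \eqref{small}.
\end{proof}

\subsection{The embedding: final estimates}

Let $W_0$ be a finite-dimensional subspace of $W(D,\delta)$. To prove \eqref{second}, it suffices to construct operators
$$
J\colon W_0\to\Pol(D_1\times D_2\times D_3),\qquad \Pi\colon\Pol(D_1\times D_2\times D_3)\to W(D,\delta)
$$
with $\|J\|\le6$, $\|\Pi\|\le9$ and $\Pi Jg=g$ for $g\in W_0$.

Regard the elements of $W_0$ as members of $\Pol(D_2)$. There is $M\ge2$ such that $\|g\|_U\le M\|g\|_{(\delta)}$ on $W_0$. Take $\Phi,\psi\in\Pol(D_1)$ from Lemma~\ref{fejer} with $\delta L\ge M$. Choose an integer $d\geq1$ with
$$
\delta L\le2^{d/2}\le\sqrt2\,\delta L,
$$
and take $R\in\Pol(D_3)$ from Lemma~\ref{RS}. Define
$$
Jg=\Phi\otimes g\otimes R,\qquad
\Pi F(y)=\iint F(x,y,z)\overline{\psi(x)}\,\overline{R(z)}\,dx\,dz.
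$$
Since $\langle\Phi,\psi\rangle=\|R\|_2=1$, we have $\Pi Jg=g$. Two applications of \eqref{tensor} give
\begin{align*}
\|Jg\|_U&\le\|g\otimes R\|_U+L2^{-d/2}\|\widehat g\|_\infty\\
&\le4\|g\|_\infty+2^{-d/2}\|g\|_U+\delta^{-1}\|\widehat g\|_\infty\le6\|g\|_{(\delta)}.
\end{align*}

For the operator $\Pi$ we first note that
$$
\|\Pi F\|_\infty\le\|\psi\|_1\|R\|_1\|F\|_\infty\le6\|F\|_U.
$$
Next, write $F=\sum_{b,c}F_{b,c}\otimes e_b\otimes e_c$ with $F_{b,c}\in\Pol(D_1)$. By \eqref{small} and \eqref{fibre},
$$
|\widehat{\Pi F}(b)|=\Big|\sum_c\overline{\widehat R(c)}\,\langle F_{b,c},\psi\rangle\Big|
\le2^{d/2}\cdot\frac3L\cdot2\|F\|_U\le9\delta\|F\|_U.
$$
So $\|\Pi\|\le9$. This proves \eqref{second}, and with it \eqref{goal} and Theorem~\ref{local}.

\section{Series with uniformly bounded partial sums}

In this section $\Gamma$ is either $\Z$ with the enumeration $0,1,-1,\ldots$, or the group of a Vilenkin system. For these systems the copies of $E$ can be localized both in space and in frequency.

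\begin{lemma}\label{localize}
Let $\dim E<\infty$, let $O\subset\widehat\Gamma$ be open and nonempty, and let $\eta>0$ and $n\ge1$. There are operators $J\colon E\to\Pol(\Gamma)$ and $\Pi\colon\Pol(\Gamma)\to E$ with $\Pi J=\id_E$, $\|J\|\le2$ and $\|\Pi\|\le1000$, such that for all $x\in E$
$$
S_nJx=0,\qquad |Jx|\le\eta\|x\|\quad\text{outside }O.
$$
For $\Gamma=\Z$, the polynomials $Jx$ have only positive frequencies.
\end{lemma}

\begin{proof}
We use the following observation. Let $\Gamma_1$ and $\Gamma_2$ be ordered groups, with $\Gamma_2$ infinite. Suppose that $\varphi,\psi\in\Pol(\Gamma_1)$ satisfy
$$
\|\widehat\varphi\|_1\le1,\qquad\|\psi\|_1\le3,\qquad\langle\varphi,\psi\rangle=1.
$$
By \eqref{goal}, there are $J_0\colon E\to\Pol(\Gamma_2)$ and a left inverse $\Pi_0$ with $\|J_0\|\le1$ and $\|\Pi_0\|\le300$. By \eqref{tensor} and \eqref{contract}, the operator $x\mapsto\varphi\otimes J_0x$ has norm at most $2$, and its left inverse $\Pi_0C_\psi$ has norm at most $900$. Moreover, $|\varphi\otimes J_0x|\le|\varphi|\,\|x\|$ pointwise.

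For a Vilenkin system, choose $k$ so large that $m=p_0\cdots p_{k-1}\ge n$ and $O$ contains a cylinder $O'$ obtained by fixing the coordinates $0,\ldots,k-1$. As an ordered group, $\Gamma$ is the product of $\Gamma_1=\bigoplus_{j\le k}\Z_{p_j}$ and $\Gamma_2=\bigoplus_{j>k}\Z_{p_j}$. Apply the observation with $\varphi=e_{\gamma_m}\mathbf 1_{O'}$ and $\psi=m\varphi$. All frequencies of $\varphi\otimes J_0x$ have the digit $1$ in position $k$, so their numbers are at least $m$.

For the circle, take $\Gamma_1=\Gamma_2=\Z$ with the usual order. Fix $t_0\in O$, and put $\varphi(t)=N^{-1}\K_N(t-t_0)$ and $\psi(t)=\V_N(t-t_0)$. For large $N$ we have $|\varphi|\le\eta$ outside $O$. Now use Lemma~\ref{transfer} with the maps
$$
\tau(a,b)=M'+a+Mb.
$$
Given a finite subset of $\Z\times\Z$, choose first $M$ and then $M'$ large. Then $\tau$ is strictly increasing on this subset and takes values greater than $n$ there. On positive integers the enumeration of $\Gamma$ agrees with the usual order, so the lemma applies. The resulting embedding is
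$$
Jx(t)=e^{2\pi iM't}\varphi(t)\,(J_0x)(Mt).
$$
The proof of Lemma~\ref{transfer} gives $\|J\|\le2$ and a left inverse of norm at most $1000$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Fix pairwise disjoint nonempty open sets $O_s\subset\widehat\Gamma$, $s\ge1$. By Lemma~\ref{localize}, we can choose inductively $n_1<n_2<\cdots$ and operators $J_s,\Pi_s$ for the data $(E_s,O_s,2^{-s},n_s)$, so that the frequencies of $J_sE_s$ have numbers in $[n_s,n_{s+1})$. Define
$$
Jx=\sum_sJ_sx_s,\qquad \Pi f=\big(\Pi_s(S_{n_{s+1}}-S_{n_s})f\big)_s,
$$
where $x=(x_s)\in C_\infty$ and the sum is understood as a formal series.

A partial sum of $Jx$ has the form $\sum_{s<t}J_sx_s+S_nJ_tx_t$. Each point lies in at most one of the sets $O_s$. So the modulus of this partial sum is at most
$$
\Big(2+\sum_s2^{-s}+2\Big)\|x\|=5\|x\|.
$$
Thus $J\colon C_\infty\to X_\infty$ and $\Pi\colon X_\infty\to C_\infty$ are bounded, and $\Pi J=\id$. This includes power series, since on the circle $Jx$ has only positive frequencies. The operator $J$ sends finitely supported sequences to polynomials, and $\Pi$ sends polynomials to finitely supported sequences. Hence $JC_0\subset X$ and $\Pi X\subset C_0$, which proves the first assertion.

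Conversely, let $X_n=S_nX$ with the norm $\|\cdot\|_U$. The map $f\mapsto(S_nf)_n$ is an isometry of $X_\infty$ into $(\bigoplus_nX_n)_{\ell^\infty}$. Fix a free ultrafilter $\mathcal U$, and send a bounded sequence $(f_n)$ to the series $f$ with coefficients $\lim_{\mathcal U}\widehat{f_n}(\gamma)$. Then $S_mf=\lim_{\mathcal U}S_mf_n$ uniformly for each $m$, so this map is a left inverse of norm $1$. Each $X_n$ is $2$-isomorphic to infinitely many of the spaces $E_s$. It follows that $X_\infty$ is isomorphic to a complemented subspace of $C_\infty$.

We finish with Pe\l czy\'nski's decomposition method \cite{Pel}. Write $C_\infty\simeq X_\infty\oplus Y$ and $X_\infty\simeq C_\infty\oplus Z$. Since each $E_s$ is repeated infinitely often, $C_\infty\simeq\ell^\infty(C_\infty)\simeq C_\infty\oplus C_\infty$. Hence
\begin{gather*}
C_\infty\simeq\ell^\infty(X_\infty)\oplus\ell^\infty(Y)\simeq X_\infty\oplus C_\infty,\\
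X_\infty\simeq C_\infty\oplus C_\infty\oplus Z\simeq C_\infty\oplus X_\infty.
\end{gather*}
Therefore $X_\infty\simeq C_\infty$.
\end{proof}

\begin{proof}[Proof of the corollary]
(a) By Theorems~\ref{local} and~\ref{global}, all finite-dimensional spaces are uniformly complemented in $X$. By duality the same holds in $X^*$. In particular, $X^*$ contains the spaces $\ell^\infty_n$ uniformly, so it has no finite cotype.

If all operators $X\to\ell^1$ factored through a Hilbert space, the closed graph theorem would bound their factorization norms by a fixed multiple of their operator norms. The identities of the spaces $\ell^1_n$ would then have bounded factorization norms, whereas these norms equal $\sqrt n$. The same argument applies to operators $X^*\to\ell^2$, because the absolutely summing norm of the identity of $\ell^2_n$ is at least $\sqrt n$. Finally, the dual of a quotient of $A(\mathbb D)$ or $H^\infty$ has cotype $2$ by \cite{BA}.

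(b) Both $X_\infty$ and $X^{**}$ contain a complemented copy of $C_\infty=C_0^{**}$. Johnson \cite{Joh} proved that $C_\infty$ contains a complemented copy of $Y^*$ for every separable $Y$. We recall the argument. Take increasing finite-dimensional subspaces $Y_n\subset Y$ with dense union. Restriction embeds $Y^*$ into $(\bigoplus_nY_n^*)_{\ell^\infty}$, and the pointwise limit on $\bigcup_nY_n$ along $\mathcal U$ gives a left inverse of norm $1$.

Enflo's space without the approximation property \cite{Enf} is separable and reflexive, so it is such a dual. So is $\ell^2$, which fails the Dunford--Pettis property. Both properties pass to complemented subspaces, and the corollary follows.
\end{proof}

\end{document}
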